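\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathbb I}
\newcommand{\NN}{\mathcal N}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\eL}{\mathscr L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sturmian Hamiltonians at every coupling]{Almost sure dimensions of Sturmian Hamiltonians at every coupling, and their analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a set of frequencies of full Lebesgue measure on which, for all $\lambda>0$ simultaneously, the spectrum of the Sturmian Hamiltonian has equal Hausdorff and box dimensions $D(\lambda)$, and the density of states is exact-dimensional with dimension $d(\lambda)$. Neither number depends on the frequency. This proves a conjecture of Bellissard, previously known for $\lambda\ge24$. We also prove that $D$ and $d$ are real analytic on $(0,\infty)$, confirming a conjecture of Cao and Qu, that $0<d<D<1$, and that both functions are $1-O(\lambda)$ as $\lambda\to0$. The main tool is an explicit system of equations for the spectral bands, which is a contraction for every positive coupling.
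\end{abstract}

\maketitle

\section{Introduction}

Let $\II:=[0,1]\setminus\mathbb Q$. Given a frequency $\alpha\in\II$, a coupling constant $\lambda>0$ and a phase $\omega\in[0,1)$, the \emph{Sturmian Hamiltonian} acts on $\ell^2(\Z)$ by
\[
(H_{\alpha,\lambda,\omega}\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda\mathbf 1_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\psi_n .
\]
Its spectrum $\Sigma_{\alpha,\lambda}$ is the same for all phases. Averaging the spectral measure of $\delta_0$ over $\omega$ gives the \emph{density of states measure} (DOS) $\NN_{\alpha,\lambda}$, whose support is $\Sigma_{\alpha,\lambda}$. We study the dimensions of these two objects.

We write $\dim_H$, $\overline{\dim}_B$ and $\dim_B$ for the Hausdorff, upper box and box dimensions. A measure $\nu$ on $\R$ is \emph{exact-dimensional} with dimension $d$ if $\log\nu([E-r,E+r])/\log r\to d$ as $r\to0$ for $\nu$-a.e.\ $E$. Its Hausdorff and packing dimensions then equal $d$.

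\subsection{Background and previous results}

For the golden mean frequency one obtains the Fibonacci Hamiltonian, which is governed by a single hyperbolic map. Here the theory covers all $\lambda>0$; see \cite{C,DG11,DGY} and the references there. The Hausdorff and box dimensions of the spectrum agree, and the DOS is exact-dimensional with a strictly smaller dimension. Both dimensions are analytic in $\lambda$ and tend to $1$ as $\lambda\to0$.

For a general $\alpha=[a_1,a_2,\dots]$, the spectrum has Lebesgue measure zero \cite{BIST}. Raymond \cite{R} described it for $\lambda>4$ by nested families of disjoint bands. For $\lambda\ge24$, these families lead to formulas for $\dim_H\Sigma_{\alpha,\lambda}$ and $\overline{\dim}_B\Sigma_{\alpha,\lambda}$ \cite{FLW,LQW,LW}. In that range, the two dimensions are less than $1$ exactly when, respectively,
\[
K_*(\alpha):=\liminf_{n\to\infty}(a_1\cdots a_n)^{1/n}\quad\text{and}\quad K^*(\alpha):=\limsup_{n\to\infty}(a_1\cdots a_n)^{1/n}
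\]
are finite. For typical frequencies there is the following conjecture from the 1980s, recorded in \cite{DG15}.

\smallskip
\noindent\textbf{Conjecture} (Bellissard). \emph{For each $\lambda>0$, the function $\alpha\mapsto\dim_H\Sigma_{\alpha,\lambda}$ is constant outside a Lebesgue null set.}
\smallskip

Damanik and Gorodetski \cite{DG15} proved this for $\lambda\ge24$. Cao and Qu strengthened their result in the same range.

\smallskip
\noindent\textbf{Theorem A} (\cite{CQ}). \emph{There are locally Lipschitz functions $D,d:[24,\infty)\to(0,1)$ such that, for a.e.\ $\alpha$ and all $\lambda\ge24$, one has $\dim_H\Sigma_{\alpha,\lambda}=\dim_B\Sigma_{\alpha,\lambda}=D(\lambda)$, and $\NN_{\alpha,\lambda}$ is exact-dimensional with dimension $d(\lambda)$. These functions satisfy formulas of Bowen and Young type. Both $D(\lambda)\log\lambda$ and $d(\lambda)\log\lambda$ have positive finite limits as $\lambda\to\infty$.}
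\smallskip

In \cite[Section 1.4]{CQ} they conjecture that $D$ and $d$ are analytic. They also name two obstacles at small coupling: the distortion estimates of \cite{LQW} are unavailable, and the bands overlap when $\lambda<4$.

Results at small coupling include \cite{Gi,Mei} for eventually periodic continued fractions, and Luna's theorem \cite{Lu} that $\dim_H\Sigma_{\alpha,\lambda}\to1$ as $\lambda\to0$ when $(a_n)$ is bounded. These frequencies form a null set. Band, Beckus and Loewy \cite{BBL1,BBL2} proved that the combinatorial hierarchy of bands persists for all $\lambda>0$, and suggested that it could help in the study of dimensions. Work in progress on a common cone field for the trace maps is described in \cite{KL}.

\subsection{Main results}

We remove the restriction on $\lambda$ and prove analyticity. For the spectrum we have:

\begin{theorem}\label{main-spec}
There are a set $\hat\II\subset\II$ of full Lebesgue measure and a function $D:(0,\infty)\to(0,1)$ with the following properties.

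(1) $\dim_H\Sigma_{\alpha,\lambda}=\dim_B\Sigma_{\alpha,\lambda}=D(\lambda)$ for all $(\alpha,\lambda)\in\hat\II\times(0,\infty)$.

(2) The pressure $\bP_\lambda(t)$ defined in \eqref{pressure} is real analytic in $(\lambda,t)\in(0,\infty)^2$. It is strictly decreasing and strictly convex in $t\ge0$, and $D(\lambda)$ is its only zero.

(3) $D$ is real analytic on $(0,\infty)$, and $D(\lambda)\ge(1+66\lambda)^{-1}$ for $\lambda\le1$.
\end{theorem}

For the DOS we have:

\begin{theorem}\label{main-dos}
With the same set $\hat\II$, there is a function $d:(0,\infty)\to(0,1)$ with the following properties.

(1) $\NN_{\alpha,\lambda}$ is exact-dimensional with dimension $d(\lambda)$ for all $(\alpha,\lambda)\in\hat\II\times(0,\infty)$.

(2) $d(\lambda)=\gamma/\eL(\lambda)$, where $\gamma=\pi^2/(12\log2)$ and $\eL(\lambda)$ is the Lyapunov exponent \eqref{lyap}.

(3) $d$ is real analytic on $(0,\infty)$, and $d(\lambda)\ge(1+66\lambda)^{-1}$ for $\lambda\le1$.

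(4) $d(\lambda)<D(\lambda)$ for all $\lambda>0$.
\end{theorem}

\begin{remark}
(i) Theorem \ref{main-spec}(1) proves Bellissard's conjecture. Part (3) of the two theorems proves the conjecture of Cao and Qu, which was open also for $\lambda\ge24$. The asymptotics at infinity in Theorem A apply to our functions, since these extend the functions of Theorem A.

(ii) For $\lambda\ge24$, strict convexity and $C^1$ regularity of the pressure in $t$ were announced in \cite[Section 3.2]{CQ}. The analogue of $d<D$ was proved in \cite{DGY} for the golden mean, and in \cite{CY} for eventually periodic frequencies and $\lambda\ge240$.
\end{remark}

On the way we extend the dimension formulas and dichotomies of \cite{FLW,LQW,LW} to all couplings, and Luna's theorem to all frequencies.

\begin{theorem}\label{main-det}
Let $\alpha\in\II$ and $\lambda>0$.

(1) $\dim_H\Sigma_{\alpha,\lambda}=s_*$ and $\overline{\dim}_B\Sigma_{\alpha,\lambda}=s^*$, where $s_*,s^*$ are the pre-dimensions \eqref{predim}. Both are unchanged when $\alpha$ is replaced by the fractional part of $1/\alpha$.

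(2) Both dimensions are positive. Moreover, $s_*<1$ if and only if $K_*(\alpha)<\infty$, and $s^*<1$ if and only if $K^*(\alpha)<\infty$.

(3) If $\lambda\le1$, then $\dim_H\Sigma_{\alpha,\lambda}\ge(1+66\lambda)^{-1}$.
\end{theorem}

The linear order in (3) is optimal, because $1-\dim_H\Sigma_{\alpha,\lambda}$ is comparable to $\lambda$ for the golden mean and small $\lambda$ \cite{DG11}.

\subsection{Sketch of the main ideas}

Each band comes with a path in the Farey graph along which all traces lie in $[-2,2]$. Write these traces as $\pm2\cos\theta_i$. The trace identities then become equations
\[
k_i\theta_i\pm\phi(\theta_i,\theta_{i-1})-\phi(\theta_i,\theta_{i+1})=j_i\pi,\qquad 1\le j_i\le k_i-1,
\]
with an explicit function $\phi$. The key fact, Lemma \ref{contraction}, is that solving for $\theta_i$ in terms of its two neighbours gives a contraction, for every $\lambda>0$ and uniformly in $k_i$ and $j_i$. This constructs the bands. It also yields distortion estimates that remain valid for complex $\lambda$.

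Overlaps cause little trouble. The bands of one order cover almost every point at most twice, and this suffices for the dimension formulas. As in \cite{CQ}, Kingman's theorem then gives almost sure limits. To prove analyticity we show that the partition functions have no zeros in a complex neighbourhood that is independent of the frequency. The bound at small coupling comes from a separate estimate on critical values of trace polynomials.

\subsection{Further remarks}

The symbolic spaces are those of \cite{R,CQ}. The relativized pressure and the Gibbs measure on the global symbolic space come from \cite{CQ}. Bounded distortion and covariation were proved for large $\lambda$ in \cite{FLW,LQW}. Indexing traces by the Farey graph is standard \cite{Bo}. Our paths are the minimal edge paths of \cite{HT}, and the multiplicities $\prod(k_i-1)$ also occur in \cite{Oh}. The proof of analyticity uses Birkhoff cones \cite{Bi,Li} and follows the general scheme of Ruelle and Rugh \cite{Rue,Rug}. Formula \eqref{resultant} is a finite version of the Manning--Przytycki formula; compare \cite{Pr}.

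We have not optimized the constant $66$, and we do not determine the first order terms of $D$ and $d$ at $\lambda=0$.

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. \emph{Constants may depend on $\lambda$ and on the exponent $t$, but not on the frequency, the order or the word}, unless we say otherwise. The symbol $|\cdot|$ denotes the Lebesgue measure of a set, the length of a word, or the sum of the entries of a nonnegative vector or matrix. Proofs of claims are enclosed by $\lhd$ and $\rhd$.

Section \ref{sec-pre} collects known facts, and Section \ref{sec-bands} constructs the bands. Theorems \ref{main-det}, \ref{main-spec} and \ref{main-dos} are proved in Sections \ref{sec-det}, \ref{sec-spec} and \ref{sec-dos}. Four technical proofs are deferred to Section \ref{sec-tech}.

\section{Preliminaries}\label{sec-pre}

\subsection{Continued fractions}

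For $\alpha=[a_1,a_2,\dots]$ define $v_n=(p_n,q_n)\in\Z^2$ by $v_{-1}=(1,0)$, $v_0=(0,1)$ and $v_{n+1}=a_{n+1}v_n+v_{n-1}$. Put $\beta_n:=(-1)^n(q_n\alpha-p_n)$. Then
\begin{equation}\label{cf}
q_n\beta_{n-1}+q_{n-1}\beta_n=1,\qquad \frac1{2q_{n+1}}\le\beta_n\le\frac1{q_{n+1}},\qquad q_{n+2}\ge2q_n,\qquad q_n\ge a_1\cdots a_n .
\end{equation}
The Gauss measure $G$ is equivalent to Lebesgue measure, and is invariant and ergodic for the shift of the digits $a_n$. By L\'evy's theorem, $\frac1n\log q_n\to\gamma$ for a.e.\ $\alpha$. For such $\alpha$ we have $\log a_n=o(n)$.

\subsection{Trace polynomials}

Let $T(E)=\left(\begin{smallmatrix}E&-1\\1&0\end{smallmatrix}\right)$. Represent the free group on two generators by sending them to $T(E)$ and $T(E-\lambda)$, and abelianize it by sending them to $(0,1)$ and $(1,1)$. Every basis of $\Z^2$ lifts to a free basis. The primitive elements above a primitive vector $v$ form one conjugacy class. This class contains a positive word in a given free basis whenever $v$ has nonnegative coordinates in that basis \cite{OZ}.

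Let $h_v(E)$ be the trace of this class, and let $\sigma_v:=\{E\in\R:|h_v(E)|\le2\}$. For example, $h_{(1,0)}=2$ and $h_{(p,1)}=E-p\lambda$. The commutator of any free basis has trace $2+\lambda^2$. Hence, for every basis $(u,v)$ of $\Z^2$, the Fricke identities read
\begin{equation}\label{fricke}
h_{v+u}+h_{v-u}=h_uh_v,\qquad h_u^2+h_v^2+h_{u+v}^2-h_uh_vh_{u+v}=4+\lambda^2 .
\end{equation}

If $v=(p,q)$ with $0\le p\le q$, then $h_v$ is the discriminant of a $q$-periodic Schr\"odinger operator. It is monic of degree $q$, and $\sigma_v$ consists of $q$ closed intervals with disjoint interiors, called \emph{bands}. Each band is mapped homeomorphically onto $[-2,2]$, and there is one critical point between consecutive bands \cite[Chapter 7]{Te}.

By \cite{BIST}, $|\Sigma_{\alpha,\lambda}|=0$, and for $n\ge1$ the polynomial $h_{v_n}$ is the trace of the transfer matrix of $H_{\alpha,\lambda,0}$ over the sites $1,\dots,q_n$. Its zeros are the eigenvalues of the restriction to these sites with a Floquet boundary condition. By unique ergodicity, their normalized counting measures converge weakly to $\NN_{\alpha,\lambda}$.

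\subsection{The symbolic spaces}

There are three \emph{types} $1,2,3$. For $a\in\N$ let
\[
A(a):=\begin{pmatrix}0&1&0\\a+1&0&a\\a&0&a-1\end{pmatrix}.
\]
A \emph{symbol} of type $\tau'$ and level $a$ is an expression $(\tau',j)_a$ with $1\le j\le\max_\tau A_{\tau\tau'}(a)$. It may follow the type $\tau$, or any symbol of type $\tau$, when $j\le A_{\tau\tau'}(a)$.

Let $\Omega^\alpha$ be the compact space of admissible sequences $x_0x_1x_2\cdots$, where $x_0\in\{1,3\}$ and $x_n$ is a symbol of level $a_n$ for $n\ge1$. The prefixes $x|_n=x_0\cdots x_n$ are the \emph{codes of order $n$}, and they form the set $\Omega_n^\alpha$. The type of a code is the type of its last entry. Let $\Omega_n^{\alpha,\circ}\subset\Omega_n^\alpha$ consist of the codes of types $2$ and $3$. Cylinders are denoted by $[x]$.

\begin{lemma}\label{count}
We have $\#\Omega_m^{\alpha,\circ}=q_m$. For $x\in\Omega_n^\alpha$ of type $1$, $2$ or $3$, the proportion of $\Omega_m^{\alpha,\circ}$ that extends $x$ tends, as $m\to\infty$, to $\beta_n$, $\beta_{n-1}$ or $\beta_{n-1}-\beta_n$ respectively.
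\end{lemma}

\begin{proof}
Fix a set of codes of order $n$, and let $N_m(\tau)$ count their extensions of order $m$ and type $\tau$. Put $X_m=N_m(2)+N_m(3)$ for $m\ge n$, and $X_{n-1}=N_n(1)-N_n(3)$. The form of $A(a)$ gives $N_{m+1}(1)-N_{m+1}(3)=X_m$, and then $X_{m+1}=a_{m+1}X_m+X_{m-1}$. Starting from $\Omega_0^\alpha$ we get $X_m=q_m$. In general $X_m=cq_m+c'(-1)^m\beta_m$, and $c=X_n\beta_{n-1}+X_{n-1}\beta_n$ by \eqref{cf}. The limits follow.
\end{proof}

These limits define a probability measure $\mu_\alpha$ on $\Omega^\alpha$. Since $\beta_{n-1}-\beta_n\ge\beta_{n+1}$,
\begin{equation}\label{mu}
(2q_{n+2})^{-1}\le\mu_\alpha([x])\le q_n^{-1}\qquad(x\in\Omega_n^\alpha).
\end{equation}

The \emph{global symbolic space} $\Omega$ consists of all admissible sequences $x_1x_2\cdots$ of symbols of arbitrary levels. We use one result about it, which does not involve $\lambda$.

\begin{proposition}[{\cite[Section 4.2]{CQ}}]\label{gibbs}
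There is a shift-invariant ergodic probability measure $\mathscr N$ on $\Omega$ such that $\mathscr N([x_1\cdots x_n])\asymp q_n^{-3}$, where $q_n$ is computed from the levels of $x_1,\dots,x_n$.
\end{proposition}

\section{The spectral bands for arbitrary coupling}\label{sec-bands}

We first solve a single equation for an angle. We then chain such equations together to construct the bands, and state the estimates on their lengths.

\subsection{The angle equation}

Fix $\lambda>0$. For $\theta,\xi\in\R$ put
\[
\Delta(\theta,\xi):=\sqrt{\lambda^2+4\sin^2\theta\sin^2\xi},\qquad
\phi(\theta,\xi):=\arctan\frac{2\sin\theta\cos\xi}{\Delta(\theta,\xi)} .
\]
For $0<\theta<\pi$, with $R(\theta):=\sqrt{4+\lambda^2/\sin^2\theta}$, we have
\begin{gather}
R\sin\phi=2\cos\xi,\qquad R\cos\phi=\Delta/\sin\theta,\label{polar}\\
\partial_\theta\phi=\frac{2\lambda^2\cos\theta\cos\xi}{(\lambda^2+4\sin^2\theta)\Delta}=\frac{\lambda^2\cot\theta}{\lambda^2+4\sin^2\theta}\tan\phi,\qquad
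\partial_\xi\phi=-\frac{2\sin\theta\sin\xi}{\Delta}.\label{dphi}
\end{gather}
Let
\[
\rho:=\max\Big\{\frac34,\ \frac2{\sqrt{4+\lambda^2}}\Big\}<1 .
\]
Then $|\sin\phi|\le\rho$ and $|\partial_\xi\phi|\le\rho$.

A \emph{move} is a triple $e=(k,\epsilon,j)$ with integers $k\ge2$ and $1\le j\le k-1$, and a sign $\epsilon=\pm1$. Put $s_e:=\sin(j\pi/k)$ and
\[
\Phi_e(\xi,\theta,\zeta):=k\theta+\epsilon\phi(\theta,\xi)-\phi(\theta,\zeta)-j\pi .
\]

\begin{lemma}\label{contraction}
For every move $e$ and all $\xi,\zeta\in\R$, the equation $\Phi_e=0$ has exactly one solution $\theta=F_e(\xi,\zeta)$ in $[0,\pi]$. At this solution,
\[
\sin\theta\asymp s_e,\qquad \partial_\theta\Phi_e\ge k/4,\qquad |\partial_\xi F_e|+|\partial_\zeta F_e|\le\rho .
\]
\end{lemma}

\begin{proof}
The values of $\Phi_e$ at $\theta=0$ and $\theta=\pi$ are $-j\pi$ and $(k-j)\pi$, so there is a zero in $(0,\pi)$. Every zero satisfies $|k\theta-j\pi|\le2\arcsin\rho<\pi$, which gives $\sin\theta\asymp s_e$.

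Consider any zero, and write $S=|\partial_\xi\Phi_e|+|\partial_\zeta\Phi_e|\le2\rho$. If $\partial_\theta\Phi_e\ge k$, then $S\le\rho\,\partial_\theta\Phi_e$.

Suppose instead that $\partial_\theta\Phi_e<k$. By \eqref{dphi},
\[
\partial_\theta\Phi_e-k=\frac{\lambda^2\cot\theta}{\lambda^2+4\sin^2\theta}\big(\tan(\epsilon\phi(\theta,\xi))-\tan\phi(\theta,\zeta)\big).
\]
Since $\Phi_e=0$, the last factor has the sign of $j\pi-k\theta$. Thus $\theta$ lies strictly between $j\pi/k$ and $\pi/2$. This forces $k\ge3$ and $|\cot\theta|\le\cot(\pi/k)\le k/\pi$. From $\lambda^2+4\sin^2\theta\ge4\lambda\sin\theta$ and the Cauchy--Schwarz inequality,
\[
|\partial_\theta\phi|+|\partial_\xi\phi|\le\frac{\frac12\lambda|\cot\theta|+2|\sin\theta\sin\xi|}{\Delta}\le\sqrt{1+\tfrac14\cot^2\theta}.
\]
Therefore
\[
(k-\partial_\theta\Phi_e)+S\le\sqrt{4+k^2/\pi^2}\le\tfrac34k .
\]
It follows that $\partial_\theta\Phi_e\ge k/4$ and $S\le\partial_\theta\Phi_e-k/4\le\frac34\partial_\theta\Phi_e$.

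So $\partial_\theta\Phi_e>0$ at every zero, and the zero is unique. The last inequality of the lemma follows by implicit differentiation.
\end{proof}

We say that a basis $(u,v)$ of $\Z^2$ \emph{has angles $(\xi,\theta)$ at $E$} if, for some homomorphism $\chi:\Z^2\to\{\pm1\}$, the numbers $\tilde h_{v'}:=\chi(v')h_{v'}(E)$ satisfy
\[
\tilde h_u=2\cos\xi,\qquad\tilde h_v=2\cos\theta,\qquad\tilde h_{v\pm u}=2\cos\xi\cos\theta\pm\Delta(\theta,\xi).
\]
Note that the numbers $\tilde h$ also satisfy \eqref{fricke}.

\begin{lemma}\label{angles}
Suppose that $(u,v)$ has angles $(\xi,\theta)$ at $E$, with $0<\theta<\pi$. Then
\begin{equation}\label{fan}
\tilde h_{lv+\epsilon u}=\epsilon R(\theta)\sin\big(l\theta+\epsilon\phi(\theta,\xi)\big)\qquad(l\in\Z,\ \epsilon=\pm1).
\end{equation}
If moreover $\theta=F_e(\xi,\zeta)$ with $e=(k,\epsilon,j)$, then $(v,kv+\epsilon u)$ has angles $(\theta,\zeta)$ at $E$.
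\end{lemma}

\begin{proof}
Both sides of \eqref{fan} satisfy $y_{l+1}+y_{l-1}=2y_l\cos\theta$. They agree for $l=0,1$ by \eqref{polar}, hence for all $l$. Put $v'=kv+\epsilon u$. If $\Phi_e=0$, then \eqref{fan} becomes
\[
\epsilon(-1)^j\,\tilde h_{v'+lv}=R(\theta)\sin\big(l\theta+\phi(\theta,\zeta)\big).
\]
The right side equals $2\cos\zeta$ for $l=0$, and $2\cos\theta\cos\zeta\pm\Delta(\zeta,\theta)$ for $l=\pm1$. It remains to multiply $\chi$ by the character that is $1$ at $v$ and $\epsilon(-1)^j$ at $v'$.
\end{proof}

\subsection{The covering structure}

Let $w=e_1\cdots e_m$ be a word of moves, possibly empty, and let $\zeta\in\R$. Consider the system
\begin{equation}\label{system}
\theta_0=0,\qquad\theta_i=F_{e_i}(\theta_{i-1},\theta_{i+1})\quad(1\le i\le m),\qquad\theta_{m+1}=\zeta .
\end{equation}
By Lemma \ref{contraction}, this is the fixed point equation of a contraction in the supremum norm, so it has a unique solution. Put $g_w(\zeta):=\theta_m$. Uniqueness gives $\theta_i=g_{e_1\cdots e_i}(\theta_{i+1})$.

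For two values of $\zeta$, the differences $d_i=|\theta_i-\theta_i'|$ satisfy $d_0=0$ and $d_i\le\rho\max(d_{i-1},d_{i+1})$. By induction,
\begin{equation}\label{backward}
d_i\le\rho\,d_{i+1}\qquad(0\le i\le m).
\end{equation}

To a transition from type $\tau$ to the symbol $(\tau',j)_a$ we assign the following word:
\[
\begin{array}{c|ccccc}
\tau\to\tau'&1\to2&2\to1&2\to3&3\to1&3\to3\\\hline
\text{word}&(2,-,1)^{a-1}&(a+2,-,j)&(a+1,-,j)&(a+1,+,j)&(a,+,j)
\end{array}
\]
For $x\in\Omega_n^\alpha$, let $w(x)$ be the concatenation of the words of its $n$ transitions. Two consecutive words cannot both be empty, so $|w(x)|\ge(n-1)/2$. The \emph{basis of $x$} is
\[
(v_{n-1},\,v_n+v_{n-1}),\qquad(v_n-v_{n-1},\,v_n),\qquad(v_{n-1},\,v_n)
\]
for $x$ of type $1$, $2$, $3$ respectively. Let a move $(k,\epsilon,j)$ act on bases by $(u,v)\mapsto(v,kv+\epsilon u)$. Using $v_{n+1}=a_{n+1}v_n+v_{n-1}$, one checks in each of the five cases that the word of a transition carries the basis of a code to the basis of its extension.

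Put $\iota=1$ if $x_0=1$, and $\iota=0$ if $x_0=3$. The basis of $x|_0$ is then $((1,0),(\iota,1))$. With $(\theta_i)$ the solution of \eqref{system} for $w(x)$, define
\[
E_x(\zeta):=\iota\lambda-2\cos\theta_1,\qquad B_x:=E_x([0,\pi]),\qquad Y_n:=\bigcup_{x\in\Omega_n^\alpha}B_x .
\]
The character $\chi(p,q)=(-1)^q$ shows that $((1,0),(\iota,1))$ has angles $(0,\theta_1)$ at $E_x(\zeta)$. By Lemma \ref{angles},
\begin{equation}\label{has-angles}
\text{the basis $(u,v)$ of $x$ has angles $(g_{w(x)}(\zeta),\zeta)$ at $E_x(\zeta)$.}
\end{equation}
In particular $h_v(E_x(\zeta))=\pm2\cos\zeta$, with a sign that depends only on $x$. Hence $E_x$ is injective on $[0,\pi]$, and $B_x$ is a band of $\sigma_v$ contained in $\sigma_u$.

The combinatorial part of the next proposition is known, by \cite{R} for $\lambda>4$ and by \cite{BBL1,BBL2} in general. We prove it for the parametrized bands $B_x$.

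\begin{proposition}\label{cover}
(1) The map $x\mapsto B_x$ is a bijection from $\Omega_n^{\alpha,\circ}$ onto the bands of $\sigma_{v_n}$. It maps the codes of type $1$ in $\Omega_n^\alpha$ injectively to bands of $\sigma_{v_n+v_{n-1}}$.

(2) For $x\in\Omega^\alpha$, the bands $B_{x|_n}$ decrease to a point $\Pi(x)$. Moreover,
\[
\Pi_*\mu_\alpha=\NN_{\alpha,\lambda},\qquad\Sigma_{\alpha,\lambda}=\Pi(\Omega^\alpha)=\bigcap_nY_n .
\]
\end{proposition}

\begin{proof}
(1) \textbf{Claim.} For a basis $(u,v)$, no band of $\sigma_{u+v}$ lies in $\sigma_u\cap\sigma_v$.

$\lhd$ On such a band, \eqref{fricke} gives
\[
(h_uh_{u+v}-2h_v)^2=4\lambda^2+(4-h_u^2)(4-h_{u+v}^2)>0,
\]
and the same holds with $u$ and $v$ exchanged. So $(h_uh_{u+v}-2h_v)(h_vh_{u+v}-2h_u)$ has no zero on the band. But its values at the two endpoints are $-4(h_u-h_v)^2$ and $4(h_u+h_v)^2$, a contradiction. $\rhd$

We prove injectivity by induction, the case $n=0$ being trivial. Let $x,x'\in\Omega_{n+1}^\alpha$ be both of type $1$ or both in $\Omega_{n+1}^{\alpha,\circ}$, and suppose $B_x=B_{x'}$. The claim, applied to $v_n$ and $v_{n+1}-v_n$, shows that they have the same type. Hence $x|_n$ and $x'|_n$ are both of type $1$ or both in $\Omega_n^{\alpha,\circ}$. Truncating solutions of \eqref{system} shows that $B_x\subset B_{x|_n}\cap B_{x'|_n}$. So these two bands coincide, and $x|_n=x'|_n$ by induction.

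If the type of $x$ is $2$, we are done. Otherwise the last moves of $w(x)$ and $w(x')$ can differ only in $j$. Let $m=|w(x)|$. A point of $B_x$ determines $\theta_m$ and $\theta_{m-1}$, because $E_{x|_n}$ is injective. It therefore determines $j$, since $|k\theta_m+\epsilon\phi(\theta_m,\theta_{m-1})-j\pi|<\pi/2$. Thus $x=x'$. Surjectivity follows from $\#\Omega_n^{\alpha,\circ}=q_n$.

(2) The bands are nested, and $|B_{x|_n}|\le2\pi\rho^{(n-1)/2}$ by \eqref{backward}. So $\Pi$ is well defined and continuous. By Lemma \ref{count}, the uniform measures on $\Omega_m^{\alpha,\circ}$ converge weakly to $\mu_\alpha$, each code being extended arbitrarily to a point of $\Omega^\alpha$. By (1), these codes correspond bijectively to the zeros of $h_{v_m}$, one in each band. Hence $\Pi_*\mu_\alpha=\NN_{\alpha,\lambda}$. Since $\mu_\alpha$ has full support, $\Pi(\Omega^\alpha)=\Sigma_{\alpha,\lambda}$. The last equality follows by compactness.
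\end{proof}

Thus the bands of one order form two families with disjoint interiors. In particular,
\begin{equation}\label{four}
\text{an interval of length $r$ meets $B_x$ for at most four $x\in\Omega_n^\alpha$ with $|B_x|>r$.}
\end{equation}

\subsection{The lengths of the bands}

For a word $w$, with $\theta_1$ given by \eqref{system}, put
\[
L_\lambda(w):=-\log\Big|\frac{d\cos\theta_1}{d\zeta}\Big|_{\zeta=\pi/2},
\]
and write $L_\lambda(x):=L_\lambda(w(x))$ for a code $x$. If $(u,v)$ is the basis of $x$, then $e^{L_\lambda(x)}$ is the value of $|h_v'|$ at the zero of $h_v$ in $B_x$.

\begin{proposition}\label{length}
Let $\lambda_0>0$. There are a disc $U\subset\mathbb C$ centred at $\lambda_0$ and constants $C>0$, $\eta\in(0,1)$ such that every function $\lambda\mapsto L_\lambda(w)$ extends holomorphically to $U$, and the following hold.

(1) For $\lambda\in U$ and $w=e_1\cdots e_m$, we have $\big|L_\lambda(w)-\sum_i\log(k_i/s_{e_i}^2)\big|\le Cm$.

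(2) If $\lambda\in U$ and $w,w'$ have a common suffix of length $l\ge0$, then for every word $z$,
\[
\big|\big(L_\lambda(wz)-L_\lambda(w)\big)-\big(L_\lambda(w'z)-L_\lambda(w')\big)\big|\le C\eta^l .
\]

(3) For $\lambda=\lambda_0$ and every code $x$, we have $|E_x'(\zeta)|\asymp e^{-L_\lambda(x)}\sin\zeta$ on $[0,\pi]$. In particular, $|B_x|\asymp e^{-L_\lambda(x)}$.
\end{proposition}

The proof is in Section \ref{pf-length}. Taking $w'$ empty in (2), and applying Schwarz's lemma to (1), we get for $\lambda\in U$
\begin{equation}\label{additive}
|L_\lambda(wz)-L_\lambda(w)-L_\lambda(z)|\le C,\qquad|L_\lambda(w)-L_{\lambda_0}(w)|\lesssim|w|\,|\lambda-\lambda_0| .
\end{equation}
For real $\lambda>0$, we obtain from \eqref{backward}, part (1) and $s_e\ge2/k$ that
\begin{equation}\label{Lbounds}
|w|\log(1/\rho)\le L_\lambda(w)\lesssim\sum_i\log k_i .
\end{equation}

\section{Dimensional properties of the spectrum for every frequency}\label{sec-det}

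We show that the partition functions are almost multiplicative, and deduce Theorem \ref{main-det}.

\subsection{Partition functions}

For $t\ge0$ let
\[
Z_n(t)=Z_n(\alpha,\lambda,t):=\sum_{x\in\Omega_n^\alpha}e^{-tL_\lambda(x)}\asymp\sum_{x\in\Omega_n^\alpha}|B_x|^t .
\]
The \emph{pre-dimensions} are
\begin{equation}\label{predim}
s_*:=\inf\{t\ge0:\liminf_nZ_n(t)=0\},\qquad s^*:=\inf\{t\ge0:\lim_nZ_n(t)=0\}.
\end{equation}
By \eqref{Lbounds},
\begin{equation}\label{slope}
Z_n(t')\le\rho^{(t'-t)(n-1)/2}Z_n(t)\qquad(t'>t).
\end{equation}
So $Z_n(t)$ grows at least exponentially for $t<s_*$, and decays at least exponentially for $t>s^*$. If $Z_n(t)$ is bounded, then $s^*\le t$. In particular $s^*\le1$, since $Z_n(1)\asymp|Y_n|\le8$.

For $\vec a\in\N^n$ define a $3\times3$ matrix $\bZ(\vec a)=\bZ(\vec a;t)$ as follows. Consider the admissible strings that start with the type $\tau$, continue with symbols of levels $\vec a$, and end in type $\tau'$. The $(\tau,\tau')$ entry is the sum of $e^{-tL_\lambda(w)}$ over these strings, $w$ being the word of the string.

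\begin{lemma}\label{mult}
Fix $\lambda>0$ and $t\ge0$.

(1) $|\bZ(a)|\asymp a^{1-t}$ for $a\in\N$, and $|\bZ(\vec a\vec b)|\asymp|\bZ(\vec a)|\,|\bZ(\vec b)|$.

(2) $Z_n(t)\asymp|\bZ(a_1\cdots a_n)|\asymp\sum_{x\in\Omega_n^{\alpha,\circ}}|B_x|^t$.

(3) For $\vec a\in\N^6$ there are positive numbers $y_\tau,y_\tau'$ with $\bZ_{\tau\tau'}(\vec a)\asymp y_\tau y'_{\tau'}$.
\end{lemma}

\begin{proof}
By \eqref{additive}, $\bZ(\vec a\vec b)\asymp\bZ(\vec a)\bZ(\vec b)$ entrywise. Proposition \ref{length}(1) and $\sum_{j=1}^{k-1}\sin^{2t}(j\pi/k)\asymp k$ give $\bZ(a)\asymp a^{1-t}Q_a$, where
\[
Q_a:=\begin{pmatrix}0&\varepsilon_a&0\\1&0&1\\1&0&\mathbf 1_{a\ge2}\end{pmatrix},\qquad\varepsilon_a:=a^{t-1}e^{-tL_\lambda((2,-,1)^{a-1})}.
\]
Here $\varepsilon_1=1$, and $0<\varepsilon_a\le C$ by \eqref{Lbounds}.

For a nonnegative row vector $c$ we have $cQ_a=(c_2+c_3,\ \varepsilon_ac_1,\ c_2+\mathbf 1_{a\ge2}c_3)$. Consider the three inequalities
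\[
c_3\le c_1,\qquad c_1\le c_2+c_3,\qquad c_2\le Cc_1 .
\]
The first always holds for $cQ_a$. If $c$ satisfies the first, then $cQ_a$ satisfies the second. If $c$ satisfies the second, then $cQ_a$ satisfies the third. So all three hold after three steps, and they persist once they hold. Column vectors obey the same recursion with the indices $1$ and $2$ exchanged.

Call a row $c$ \emph{balanced} if $c_1\asymp c_2+c_3$, and a column $r$ \emph{balanced} if $r_2\asymp r_1+r_3$. For such vectors,
\begin{equation}\label{balanced}
cr\le|c||r|\lesssim(c_2+c_3)(r_1+r_3)\lesssim c_2r_2+c_1r_1+c_3r_3=cr .
\end{equation}
If $\vec a$ has length at least three, splitting off three digits shows that $c\bZ(\vec a)$ and $\bZ(\vec a)r$ are balanced for all $c,r\ge0$. For $c=(1,0,1)$ or $(1,1,1)$ and for $r=(1,1,1)^T$ they are balanced at every length, because these vectors already satisfy the three inequalities.

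Now (1) and (2) follow from \eqref{balanced} and $Z_n(t)=(1,0,1)\bZ(a_1\cdots a_n)(1,1,1)^T$. For (3), split $\vec a$ into two halves and apply \eqref{balanced} to a row of the first matrix and a column of the second. No row or column vanishes.
\end{proof}

We need two more estimates, proved in Sections \ref{pf-decay} and \ref{pf-mean}.

\begin{lemma}\label{decay}
For each $\lambda>0$ there is $c>0$ such that $Z_n(\alpha,\lambda,1)\lesssim e^{-cn}$ for all $\alpha$ and $n$.
\end{lemma}

\begin{lemma}\label{mean}
If $0<\lambda\le1$, then for all $\alpha$ and $n\ge1$,
\[
\frac1{q_n}\sum_{x\in\Omega_n^{\alpha,\circ}}L_\lambda(x)\le(1+66\lambda)\log q_n+68 .
\]
\end{lemma}

\subsection{Proof of Theorem \ref{main-det}}

(1) In this part, constants may depend on $\alpha$. The covers $Y_n$ give $\dim_H\Sigma_{\alpha,\lambda}\le s_*$.

Let $0<t<s_*$. Choose a probability measure $\nu_m$ on $\Omega^\alpha$ that gives mass $e^{-tL_\lambda(x)}/Z_m(t)$ to $[x]$ for each $x\in\Omega_m^\alpha$. Let $\nu$ be a weak limit point of $(\nu_m)$. For $x\in\Omega_n^\alpha$ and $m>n$, \eqref{additive} and Lemma \ref{mult} give
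\[
\nu_m([x])\lesssim\frac{|B_x|^t\,|\bZ(a_{n+1}\cdots a_m)|}{Z_m(t)}\lesssim\frac{|B_x|^t}{Z_n(t)},
\]
and the same bound holds for $\nu$.

Let $I$ be an interval of length $r<4$. For each $x\in\Pi^{-1}(I)$ there is an $n\ge0$ with $|B_{x|_{n+1}}|\le r<|B_{x|_n}|$. Fix $n$. A code of order $n$ has at most $3a_{n+1}$ extensions of order $n+1$, so by \eqref{four} at most $12a_{n+1}$ codes $x|_{n+1}$ occur. Their bands lie in an interval of length $3r$, so their total length is at most $6r$. By H\"older's inequality and Lemma \ref{mult},
\[
\Pi_*\nu(I)\lesssim\sum_{n\ge0}\frac{a_{n+1}^{1-t}\,r^t}{Z_{n+1}(t)}\asymp r^t\sum_{n\ge0}\frac1{Z_n(t)}\lesssim r^t .
\]
The mass distribution principle gives $\dim_H\Sigma_{\alpha,\lambda}\ge t$.

Next suppose $s^*<t\le1$. For each $x\in\Omega_n^\alpha$ with $|B_x|>r$, consider the bands of its extensions of order $n+1$ that have length at most $r$. They can be covered by
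\[
\min\{3a_{n+1},\,2|B_x|/r\}\le3a_{n+1}^{1-t}(|B_x|/r)^t
\]
or fewer intervals of length $r$. Together these intervals cover $\Sigma_{\alpha,\lambda}$, and their number is $\lesssim r^{-t}\sum_nZ_{n+1}(t)\lesssim r^{-t}$. Hence $\overline{\dim}_B\Sigma_{\alpha,\lambda}\le s^*$, which is trivial when $s^*=1$.

Conversely, let $t>t'>\overline{\dim}_B\Sigma_{\alpha,\lambda}$. Every $B_x$ meets the spectrum. By \eqref{four}, the number of $x\in\Omega_n^\alpha$ with $|B_x|>2^{-l}$ is $\lesssim2^{lt'}$, uniformly in $n$. Summing over dyadic scales shows that $Z_n(t)$ is bounded, so $s^*\le t$.

Finally, $Z_{n+1}(\alpha,\lambda,t)\asymp a_1^{1-t}Z_n([a_2,a_3,\dots],\lambda,t)$ by Lemma \ref{mult}. This gives the invariance.

(2) At most $q_{i-1}+q_{i-2}$ codes of order $i-1$ have type $1$, and each has mass $\beta_{i-1}$. So the $i$-th transition is $1\to2$ with $\mu_\alpha$-probability at most $2/a_i$. By \eqref{Lbounds}, this transition contributes $O(a_i)$ to the upper bound for $L_\lambda$, and any other contributes $O(\log2a_i)$. Hence, for $n\ge2$,
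\[
\int L_\lambda(x|_n)\,d\mu_\alpha(x)\lesssim\sum_{i\le n}\log2a_i\lesssim\log q_n .
\]
By Markov's inequality and \eqref{mu}, at least $q_n/2$ codes of order $n$ satisfy $L_\lambda\le C\log q_n$. Thus $Z_n(t)\ge q_n^{1-Ct}/2$, and $s_*>0$.

By Lemma \ref{mult}, $\log Z_n(t)=(1-t)\log(a_1\cdots a_n)+O(n)$. So $K_*=\infty$ implies $s_*=1$, and $K^*=\infty$ implies $s^*=1$. On the other hand, $Z_n(t)\le Z_n(0)^{1-t}Z_n(1)^t$ for $0<t<1$. By Lemma \ref{decay}, along any sequence on which $(a_1\cdots a_n)^{1/n}$ is bounded, $Z_n(t)\to0$ for some $t<1$. This proves both converses.

(3) Lemma \ref{mean} and Jensen's inequality give $Z_n(t)\ge e^{-68t}q_n^{1-t(1+66\lambda)}$. \qed

\section{Almost sure dimensional properties of the spectrum}\label{sec-spec}

We define the pressure, prove that it is analytic and strictly convex, and deduce Theorem \ref{main-spec}.

\subsection{Analyticity of the pressure}

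Fix $\lambda>0$ and $t\ge0$. By Lemma \ref{mult}, $\log Z_n$ is almost additive over the Gauss map, and $\log Z_1=(1-t)\log a_1+O(1)$ is integrable. So the \emph{pressure}
\begin{equation}\label{pressure}
\bP_\lambda(t):=\lim_{n\to\infty}\frac1n\int_\II\log\sum_{x\in\Omega_n^\alpha}|B_x|^t\,dG(\alpha)
\end{equation}
exists and is finite. By Kingman's theorem,
\begin{equation}\label{kingman}
\tfrac1n\log Z_n(\alpha,\lambda,t)\to\bP_\lambda(t)
\end{equation}
for a.e.\ $\alpha$. Since $Z_n(0)\asymp q_n$, we have $\bP_\lambda(0)=\gamma$.

Let $\II_1$ be the full measure set of $\alpha$ for which $\frac1n\log q_n\to\gamma$ and \eqref{kingman} holds for all rational $\lambda,t>0$.

By Proposition \ref{length}, $Z_n$ is holomorphic in $(\lambda,t)\in U\times\mathbb C$. The following lemma is proved in Section \ref{pf-zero}.

\begin{lemma}\label{zero-free}
Let $\lambda_0,t_0>0$. There are a bidisc $W\subset\mathbb C^2$ centred at $(\lambda_0,t_0)$, an integer $N$ and a constant $C$ such that
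\[
0<|Z_n(\alpha,\lambda,t)|\le C^nq_n
\]
for all $\alpha\in\II$, all $(\lambda,t)\in W$ and all positive multiples $n$ of $N$.
\end{lemma}

\begin{proposition}\label{analytic}
The function $\bP_\lambda(t)$ is real analytic on $(0,\infty)^2$, and \eqref{kingman} holds for all $\alpha\in\II_1$, $\lambda>0$ and $t\ge0$.
\end{proposition}

\begin{proof}
Let $\alpha\in\II_1$, and let $n$ run through the multiples of $N$. On $W$, take the branch of $\frac1n\log Z_n$ that is real at real points. These functions have real parts bounded above, and they converge at real points with rational coordinates. By the Borel--Carath\'eodory inequality they are locally bounded. By Vitali's theorem they converge on $W$ to a holomorphic function, which is determined by its values at the rational points. So this function does not depend on $\alpha\in\II_1$.

At real points, $\log Z_{n+1}-\log Z_n=O(\log2a_{n+1})=o(n)$, so the whole sequence converges. To identify the limit at a given real point with $\bP_\lambda(t)$, choose $\alpha\in\II_1$ satisfying \eqref{kingman} at that point. The case $t=0$ follows from $Z_n(0)\asymp q_n$.
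\end{proof}

\subsection{Strict convexity}

\begin{proposition}\label{convex}
For each $\lambda>0$, the function $\bP_\lambda$ is strictly convex on $[0,\infty)$.
\end{proposition}

\begin{proof}
Convexity follows from H\"older's inequality. Fix $0\le t_1<t_2$, put $t=(t_1+t_2)/2$, and let
\[
\Lambda(\vec a):=\log|\bZ(\vec a;t_1)|+\log|\bZ(\vec a;t_2)|-2\log|\bZ(\vec a;t)| .
\]
Then $\Lambda\ge0$ by Cauchy--Schwarz, and $\Lambda(\vec a\vec b)\ge\Lambda(\vec a)+\Lambda(\vec b)-C_1$ by Lemma \ref{mult}.

\smallskip
\textbf{Claim.} $\Lambda$ is unbounded.

$\lhd$ Take a constant digit $a\ge2$. The two-sided sequences of transitions of level $a$ form a mixing subshift of finite type. Let $z_i$ be the word of the $i$-th transition; it is nonempty. By Proposition \ref{length}(2),
\[
\varphi:=\lim_{n\to\infty}\big(L_\lambda(z_{-n}\cdots z_0)-L_\lambda(z_{-n}\cdots z_{-1})\big)
\]
is H\"older continuous, and its Birkhoff sums differ from $L_\lambda(z_0\cdots z_{n-1})$ by $O(1)$. So, for the constant string $a\cdots a$ of length $n$, the quantity $\frac1n\log|\bZ(a\cdots a;s)|$ tends to the topological pressure of $-s\varphi$. This pressure is strictly convex in $s$ unless $\varphi$ is cohomologous to a constant \cite[Chapter 4]{PP}.

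By \eqref{Lbounds}, $\varphi=O(\log a)$ at a fixed point $3\to3$, whereas its average on a cycle $1\to2\to1$ is at least $\frac a2\log(1/\rho)$. For large $a$ these values differ. Hence $\Lambda(a\cdots a)\to\infty$ as $n\to\infty$. $\rhd$

\smallskip
Choose $\vec b$ with $\Lambda(\vec b)\ge2C_1+1$. By the ergodic theorem there are $\alpha\in\II_1$ and $c>0$ such that $a_1\cdots a_n$ contains at least $cn$ disjoint copies of $\vec b$ for large $n$. Cutting at their ends gives $\Lambda(a_1\cdots a_n)\ge cn$. Therefore $\bP_\lambda(t_1)+\bP_\lambda(t_2)-2\bP_\lambda(t)\ge c$.
\end{proof}

\subsection{Proof of Theorem \ref{main-spec}}

We prove the theorem for $\alpha\in\II_1$; the set $\hat\II\subset\II_1$ is chosen in the next section. By \eqref{slope}, $\partial_t\bP_\lambda(t)\le\frac12\log\rho<0$. Lemma \ref{decay} gives $\bP_\lambda(1)<0$. Since $s_*>0$, we have $\bP_\lambda(t)>0$ for small $t>0$. So $\bP_\lambda$ has a unique zero $D(\lambda)$, and it lies in $(0,1)$. With Propositions \ref{analytic} and \ref{convex}, this proves (2).

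By \eqref{kingman}, $s_*=s^*=D(\lambda)$, and (1) follows from Theorem \ref{main-det}(1). The analytic implicit function theorem and Theorem \ref{main-det}(3) give (3). \qed

\section{Almost sure dimensional properties of the density of states}\label{sec-dos}

We find the rate at which typical bands shrink, and then compute the local dimension of the DOS.

\subsection{The Lyapunov exponent}

For $x\in\Omega$, let $w_n(x)$ be the concatenated word of the $n$ transitions $x_1\to\cdots\to x_{n+1}$. By \eqref{additive}, $L_\lambda(w_n(x))$ is almost additive over the shift.

Both $L_\lambda(w_1(x))$ and $|w_1(x)|$ are $O(a)$ when $x_2=(2,1)_a$, and $O(\log2a)$ when $x_2$ is one of the other $2a+1$ symbols of level $a$. Each symbol of level $a$ has $\mathscr N$-measure $\asymp a^{-3}$, so both functions are integrable. Hence the limit
\begin{equation}\label{lyap}
\eL(\lambda):=\lim_{n\to\infty}\frac1n\int_\Omega L_\lambda(w_n(x))\,d\mathscr N(x)
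\end{equation}
exists and is finite. It is positive by \eqref{Lbounds}.

\begin{proposition}\label{lln}
The function $\eL$ is real analytic on $(0,\infty)$. There is a full measure set $\hat\II\subset\II_1$ such that, for $\alpha\in\hat\II$ and $\mu_\alpha$-a.e.\ $x$, we have $L_\lambda(x|_n)/n\to\eL(\lambda)$ for all $\lambda>0$.
\end{proposition}

\begin{proof}
By the theorems of Birkhoff and Kingman, there is a set $\Omega'$ with $\mathscr N(\Omega')=1$ on which $\sup_n|w_n(x)|/n<\infty$ and $L_\lambda(w_n(x))/n\to\eL(\lambda)$ for all rational $\lambda>0$. For $x\in\Omega'$, the holomorphic functions $L_\lambda(w_n(x))/n$ are uniformly bounded on each disc $U$, by \eqref{additive}. By Vitali's theorem they converge to a holomorphic function independent of $x\in\Omega'$. Kingman's theorem identifies it with $\eL$ at each real point.

Let $\mathsf m$ be the image on $\Omega$ of $\int\mu_\alpha\,d\alpha$ under deletion of $x_0$. The frequencies with prescribed digits $a_1,\dots,a_n$ have Lebesgue measure at most $q_n^{-2}$. So \eqref{mu} and Proposition \ref{gibbs} give
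\[
\mathsf m([x_1\cdots x_n])\le q_n^{-3}\lesssim\mathscr N([x_1\cdots x_n]).
\]
Thus $\mathsf m\ll\mathscr N$, and $\mathsf m(\Omega')=1$. Let $\hat\II$ be the set of $\alpha\in\II_1$ such that $x_1x_2\cdots\in\Omega'$ for $\mu_\alpha$-a.e.\ $x$. It has full measure. By \eqref{additive}, the omitted first transition does not affect the limit.
\end{proof}

\subsection{Proof of Theorem \ref{main-dos}}

Put $d(\lambda):=\gamma/\eL(\lambda)$. Then (2) holds, and $d$ is analytic. Fix $\alpha\in\hat\II$, $\lambda>0$ and a small $\delta>0$, and write $\eL=\eL(\lambda)$.

(1) For $\mu_\alpha$-a.e.\ $x$ we have $|B_{x|_n}|=e^{-n\eL+o(n)}$. Also $\NN_{\alpha,\lambda}(B_{x|_n})\ge\mu_\alpha([x|_n])=e^{-n\gamma+o(n)}$. So the upper local dimension of $\NN_{\alpha,\lambda}$ is at most $\gamma/\eL$ almost everywhere.

Let $X_N$ be the set of $x$ with $|B_{x|_n}|>e^{-n(\eL+\delta)}$ for all $n\ge N$, and let $\nu_N:=\Pi_*(\mu_\alpha|_{X_N})$. By \eqref{four} and \eqref{mu}, an interval of length $e^{-n(\eL+\delta)}$ with $n\ge N$ has $\nu_N$-measure at most $4/q_n$. So the lower local dimension of $\nu_N$ is at least $\gamma/(\eL+\delta)$ everywhere. Since $\nu_N\le\NN_{\alpha,\lambda}$, the differentiation theorem for measures shows that the two measures have the same lower local dimension $\nu_N$-almost everywhere. As $\mu_\alpha(X_N)\to1$, we may let $N\to\infty$ and then $\delta\to0$.

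(3) Since $\frac1n\log q_n\to\gamma$, the ratio $q_{n+2}/q_n$ is bounded along a subsequence. Along it, \eqref{mu} shows that the uniform measure on $\Omega_n^{\alpha,\circ}$ is at most a constant times $\mu_\alpha$. Hence a proportion $1-o(1)$ of these codes satisfy $L_\lambda\ge n(\eL-\delta)$. Since $L_\lambda\ge0$, Lemma \ref{mean} gives $\eL\le(1+66\lambda)\gamma$ for $\lambda\le1$.

(4) For large $n$, the codes of order $n$ with $L_\lambda\le n(\eL+\delta)$ carry at least half of $\mu_\alpha$. There are thus at least $q_n/2$ of them. Hence $\bP_\lambda(t)\ge\gamma-t\eL$ for $t\ge0$. With $D=D(\lambda)$, Proposition \ref{convex} gives
\[
\gamma-\tfrac12D\eL\le\bP_\lambda(D/2)<\tfrac12\big(\bP_\lambda(0)+\bP_\lambda(D)\big)=\tfrac12\gamma .
\]
Therefore $d(\lambda)<D(\lambda)<1$. \qed

\section{Proofs of technical results}\label{sec-tech}

\subsection{Proof of Proposition \ref{length}}\label{pf-length}

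We extend \eqref{system} to a complex strip and write $L_\lambda$ as a sum of local terms. Let $\rho$ correspond to $\lambda_0$, and fix $\rho_1\in(\rho,1)$.

\emph{Step 1: complex extension.} The function $\phi$ is periodic in both angles, and it is holomorphic and bounded on a uniform complex neighbourhood of $\{\lambda_0\}\times\R^2$. So the first and second derivatives of $\Phi_e/k$ in $(\lambda,\xi,\theta,\zeta)$ are bounded near the real points, independently of $e$. At the real zeros, $\partial_\theta\Phi_e/k\ge1/4$. The implicit function theorem therefore applies on polydiscs of a size independent of $e$.

We obtain $\delta>0$ such that, with $V=\{|\operatorname{Im}z|<\delta\}$, every $F_e$ extends holomorphically to $|\lambda-\lambda_0|<\delta$, $(\xi,\zeta)\in V^2$, and satisfies
\[
|\partial_\xi F_e|+|\partial_\zeta F_e|\le\rho_1,\qquad\operatorname{Re}\partial_\theta\Phi_e\ge k/8,\qquad|\nabla_{\lambda,\xi,\zeta}F_e|\le C/k .
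\]
In particular $\theta=F_e(\xi,\zeta)$ is within $O(\delta/k)$ of its value at $(\lambda_0,\operatorname{Re}\xi,\operatorname{Re}\zeta)$. Recall that $s_e\ge2/k$. After decreasing $\delta$, the quantities
\[
\frac{\sin\theta}{s_e},\qquad\Delta(\theta,\zeta),\qquad\frac{\partial_\theta\Phi_e}k,\qquad1-\kappa\,\partial_\xi F_e\quad(|\kappa|<1)
\]
all lie in a fixed compact subset of the right half-plane. Hence
\[
b_e(\xi,\zeta,\kappa):=\log\frac{s_e^2\,\Delta(\theta,\zeta)\,\partial_\theta\Phi_e\,(1-\kappa\,\partial_\xi F_e)}{2k\sin^2\theta}
\]
has a holomorphic branch that is real at real points and bounded independently of $e$.

Let $V'=\{|\operatorname{Im}z|\le(1+\rho_1)\delta/2\}$. Choose $U$ so small that $F_e(V^2)\subset V'$ for all $e$ and all $\lambda\in U$. By Cauchy's estimates, the $b_e$ are uniformly Lipschitz on $V'\times V'\times\{|\kappa|\le\rho_1\}$. For $(\lambda,\zeta)\in U\times V$, the system \eqref{system} has a unique solution with $\theta_1,\dots,\theta_m\in V'$. These angles are holomorphic and uniformly bounded. Inequality \eqref{backward} holds with $\rho_1$ in place of $\rho$. So $|g_w'|\le\rho_1$ on $V$, and $|g_w''|\le C$ on $V'$.

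\emph{Step 2: the derivative.} Put $\kappa_i=g'_{e_1\cdots e_{i-1}}(\theta_i)$ and $b_i=b_{e_i}(\theta_{i-1},\theta_{i+1},\kappa_i)$. Differentiate $\theta_i=F_{e_i}(g_{e_1\cdots e_{i-1}}(\theta_i),\theta_{i+1})$ and use \eqref{dphi}. This gives
\[
\sin\theta_i\,\frac{d\theta_i}{d\theta_{i+1}}=\frac{\sin\theta_i\ \partial_\zeta F_{e_i}}{1-\kappa_i\,\partial_\xi F_{e_i}}=-\frac{s_{e_i}^2}{k_i}\,e^{-b_i}\sin\theta_{i+1}.
\]
Multiplying over $i$, we obtain
\begin{equation}\label{local-sum}
\sin\theta_1\frac{d\theta_1}{d\zeta}=(-1)^me^{-L_\lambda(w,\zeta)}\sin\zeta,\qquad L_\lambda(w,\zeta):=\sum_{i=1}^m\Big(\log\frac{k_i}{s_{e_i}^2}+b_i\Big).
\end{equation}
Thus $L_\lambda(w,\pi/2)$ is the required extension of $L_\lambda(w)$, and (1) holds.

\emph{Step 3: two comparisons.}

(a) Replacing $\zeta\in V'$ by $\zeta'\in V'$ changes $b_i$ by $O(\rho_1^{m-i}|\zeta-\zeta'|)$. This follows from \eqref{backward} and the Lipschitz bounds of Step 1. Together with \eqref{local-sum}, it proves (3).

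(b) Take two words with a common suffix of length $l$, and the same $\zeta\in V$. Number the positions of this suffix by $1,\dots,l$, and let $d_i$ be the distance between the two angles at position $i$. Then $d_0\le C$, $d_{l+1}=0$, and $d_i\le\rho_1\max(d_{i-1},d_{i+1})$ for $1\le i\le l$. Downward induction gives $d_i\le\rho_1d_{i-1}$, so $d_i\le C\rho_1^i$. In particular the two functions $g$ differ by $O(\rho_1^l)$ on $V$, and so do their derivatives on $V'$. The same applies to the prefixes that define $\kappa_i$. Hence, for $\zeta\in V'$, the two terms $b$ at position $i$ differ by $O(\rho_1^i)$.

To prove (2), expand the four values of $L_\lambda$ by \eqref{local-sum}. The terms $\log(k/s_e^2)$ cancel. The terms belonging to $z$ contribute $O(\rho_1^l)$ by (b). For the last $\lfloor l/2\rfloor$ moves of $w$ and $w'$, use (b) to compare $wz$ with $w'z$, and $w$ with $w'$. For the earlier moves, use (a) to compare $wz$ with $w$, and $w'z$ with $w'$; appending $z$ only changes the boundary value $\zeta$ by a bounded amount. Each group contributes $O(\rho_1^{l/2})$. So (2) holds with $\eta=\sqrt{\rho_1}$. \qed

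\subsection{Proof of Lemma \ref{decay}}\label{pf-decay}

A large digit removes a fixed fraction of the cover, and bounded digits are handled by compactness. Throughout, $t=1$.

\smallskip
\textbf{Claim.} There are $a^*$ and $c>0$ such that $|Y_{n+1}|\le(1-c)|Y_n|$ whenever $a_{n+1}\ge a^*$.

$\lhd$ Let $x\in\Omega_n^{\alpha,\circ}$ have basis $(u,v_n)$. Then $v_{n+1}=kv_n+\epsilon u$, where $k\in\{a_{n+1},a_{n+1}+1\}$. By \eqref{has-angles} and \eqref{fan}, at $E_x(\theta)$ we have
\[
|h_{v_{n+1}}|=R(\theta)|\sin\psi|,\qquad|h_{v_{n+1}+v_n}|=R(\theta)|\sin(\psi+\theta)|,
\]
where $\psi=k\theta+\epsilon\phi(\theta,g_{w(x)}(\theta))$. Choose $\theta_*\le\pi/6$ so that $R>4$ on $(0,\theta_*]$. If $\theta\in[\theta_*/2,\theta_*]$ and $\psi\in[\pi/6,2\pi/3]+\pi\Z$, then both traces exceed $2$ in modulus, so $E_x(\theta)\notin Y_{n+1}$.

Since $\psi'=k+O(1)$, these $\theta$ have measure at least $\theta_*/8$ when $k$ is large. By Proposition \ref{length}(3), a fixed fraction of each $B_x$ is thus removed. By Lemma \ref{mult}(2), these bands have total length $\asymp|Y_n|$. $\rhd$

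\smallskip
Let $m_n=\sup_{\vec a\in\N^n}|\bZ(\vec a)|$. This sequence is bounded, and $m_{n+l}\lesssim m_nm_l$. It therefore suffices to show that $\inf_nm_n=0$.

Otherwise there are arbitrarily long strings $\vec a$ with $|\bZ(\vec a)|\gtrsim1$. By the claim, they contain a bounded number of digits $\ge a^*$. By Lemma \ref{mult}(1) and the boundedness of $m_n$, all their substrings also satisfy $|\bZ|\gtrsim1$. So there are arbitrarily long strings of digits $<a^*$ all of whose prefixes satisfy $|\bZ|\gtrsim1$. By compactness, there is a frequency $\alpha$ with $\inf_n|Y_n|>0$. This contradicts $|\Sigma_{\alpha,\lambda}|=0$. \qed

\subsection{Proof of Lemma \ref{mean}}\label{pf-mean}

We express the sum through the critical values of $h=h_{v_n}$, and bound each of them in terms of its gap label. Since $h$ is monic of degree $q_n$, factoring $h$ and $h'$ gives
\begin{equation}\label{resultant}
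\sum_{x\in\Omega_n^{\alpha,\circ}}L_\lambda(x)=\sum_{h(E)=0}\log|h'(E)|=q_n\log q_n+\sum_{h'(E)=0}\log|h(E)| .
\end{equation}

\emph{Step 1: rotation numbers.} The universal cover of $\mathrm{SL}_2(\R)$ acts on the universal cover of $\R\mathbb P^1=\R/\Z$. Lift $T(E)$ continuously so that its translation number is $0$ for $E\ge2$. Lifting the two generators accordingly, we obtain a translation number $r_v(E)$ for each primitive $v$, with $r_{(1,0)}=0$. We use three standard facts.

First, if $|h_v|<2$, then $h_v=2\cos\pi r_v$. Otherwise $r_v\in\Z$, and $h_v$ has sign $(-1)^{r_v}$. Second, by oscillation theory, $r_{v_n}$ takes the values $1,\dots,q_n-1$ at the critical points of $h$. Third, the translation number is a homogeneous quasimorphism of defect one \cite[Chapter 2]{Cal}. So for every basis $(u,v)$,
\begin{equation}\label{defect}
|r_{u+av}-r_u-ar_v|\le1\qquad(a\in\Z).
\end{equation}

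Put $J_i=q_ir_{v_{i+1}}-q_{i+1}r_{v_i}$. Then $J_{-1}=0$, and $|J_i+J_{i-1}|\le q_i$ by \eqref{defect}. By \eqref{cf}, $|J_i|\le4q_i$. Therefore
\begin{equation}\label{discrepancy}
\Big|\frac{r_{v_m}}{q_m}-\frac{r_{v_n}}{q_n}\Big|\le\sum_{i\ge m}\frac4{q_{i+1}}\le\frac{16}{q_{m+1}}\qquad(0\le m<n).
\end{equation}

\emph{Step 2: a large critical value forces resonances.} Fix the critical point at which $r_{v_n}=j$, and write $|h|=2\cosh(\lambda M)$ there. Suppose that $M\ge1$. Let $I_v$ be an integer nearest to $r_v$. We claim that for every primitive $v$,
\begin{equation}\label{resonance}
|r_v-I_v|\le\frac{|\det(v,v_n)|}{4M}.
\end{equation}
We may assume that $|h_v|<2$. Take a free basis whose first element lies above $v$, with matrices $X$ and $Y$. After conjugation, $X$ is a rotation. The polar decomposition of $Y$ shows that the commutator has trace $2+\sin^2(\pi r_v)(\|Y\|-\|Y\|^{-1})^2$. This equals $2+\lambda^2$, so $\log\|Y^{\pm1}\|\le\lambda/(2|\sin\pi r_v|)$.

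The class above $v_n$ contains a word with exactly $|\det(v,v_n)|$ factors $Y^{\pm1}$, the others being $X^{\pm1}$. Its spectral radius is $e^{\lambda M}$. Hence $2M|\sin\pi r_v|\le|\det(v,v_n)|$, and \eqref{resonance} follows from $|\sin\pi r_v|\ge2|r_v-I_v|$.

Suppose now that $(u,v)$ is a basis, and that $u$, $v$ and $u+v$ all satisfy $|\det(\cdot,v_n)|\le M$. By \eqref{resonance}, their traces have modulus at least $\sqrt2$ and signs $(-1)^I$. By \eqref{fricke}, $h_uh_vh_{u+v}\ge2-\lambda^2>0$, so $I_{u+v}-I_u-I_v$ is even. Its modulus is at most $7/4$, by \eqref{defect} and \eqref{resonance}. Thus
\begin{equation}\label{linear}
I_{u+v}=I_u+I_v .
\end{equation}

\emph{Step 3: the gap label.} Let $\Gamma_i=|\det(v_i,v_n)|$. These numbers are nonincreasing for $-1\le i\le n$, with $\Gamma_{n-1}=1$. For $i<n$ we have $q_n=q_{i+1}\Gamma_i+q_i\Gamma_{i+1}$, so
\begin{equation}\label{Gamma}
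q_{i+1}\Gamma_i\le q_n\le2q_{i+1}\Gamma_i .
\end{equation}
Let $m\ge-1$ be minimal with $\Gamma_m\le M$. For $m<i<n$ and $0\le l\le a_{i+1}$,
\[
|\det(lv_i+v_{i-1},v_n)|=\Gamma_{i-1}-l\Gamma_i\le M .
\]
So \eqref{linear} gives $I_{v_{i+1}}=a_{i+1}I_{v_i}+I_{v_{i-1}}$. Hence there are integers $k,k'$ with $I_{v_i}=kp_i+k'q_i$ for $m\le i\le n$. In particular $kp_n\equiv j\pmod{q_n}$. Thus $k\ne0$, and different $j$ give different $k$. Also $m\ge0$, since $m=-1$ would give $k=I_{(1,0)}=0$.

By \eqref{resonance}, \eqref{discrepancy} and \eqref{Gamma},
\[
\frac{|k|\Gamma_m}{q_n}=\Big|I_{v_m}-\frac{q_mj}{q_n}\Big|\le\frac{\Gamma_m}{4M}+\frac{16q_m}{q_{m+1}}\le\frac{\Gamma_m}{4M}+\frac{32q_m\Gamma_m}{q_n}.
\]
Since $q_m\le q_n/\Gamma_{m-1}<q_n/M$, we conclude that $M\le33q_n/|k|$.

At every critical point, $\log|h|\le\log2+\lambda M$. The values $M<1$ sum to at most $q_n$. The others correspond to fewer than $q_n$ distinct nonzero integers $k$, so they sum to at most $66q_n(1+\log q_n)$. Inserting this in \eqref{resultant} proves the lemma. \qed

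\subsection{Proof of Lemma \ref{zero-free}}\label{pf-zero}

We write $Z_n$ as a product of transfer operators. At real parameters, long blocks of this product are close to rank one, and this property survives a small complex perturbation.

\emph{Step 1: the operators.} For distinct words put $\operatorname{dist}(w,w')=\eta^l$, where $l$ is the length of their longest common suffix. Let $\mathcal H$ be the Banach space of bounded complex functions $f(\tau,w)$ of a type and a word that are Lipschitz in $w$, with norm $\|f\|=\|f\|_\infty+\operatorname{Lip}f$. Define
\[
(\mathcal M_af)(\tau,w):=a^{t-1}\sum_{\tau\to(\tau',j)_a}e^{-t(L_\lambda(wz)-L_\lambda(w))}f(\tau',wz),
\]
where $z$ is the word of the transition. With $\nu_0(f):=\frac12(f(1,\emptyset)+f(3,\emptyset))$,
\begin{equation}\label{product}
Z_n=2(a_1\cdots a_n)^{1-t}\,\nu_0(\mathcal M_{a_1}\cdots\mathcal M_{a_n}1).
\end{equation}

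Let $(\lambda,t)$ lie in a small complex neighbourhood of $(\lambda_0,t_0)$, with $\operatorname{Re}t>0$. By Proposition \ref{length}(2), each term of the sum defines an operator of norm $\lesssim|e^{-tL_\lambda(z)}|$. For the $O(a)$ transitions other than $1\to2$, this is $\lesssim a^{-\operatorname{Re}t}$ by Proposition \ref{length}(1). For $z=(2,-,1)^{a-1}$, \eqref{additive} and \eqref{Lbounds} give
\[
\operatorname{Re}\big(tL_\lambda(z)\big)\ge(a-1)\big(t_0\log(1/\rho)-C|t-t_0|-C|\lambda-\lambda_0|\big)\ge c(a-1).
\]
Hence $\|\mathcal M_a\|\le C$ for all $a$. This gives the upper bound in the lemma. By Cauchy's estimates, the maps $(\lambda,t)\mapsto\mathcal M_a$ are Lipschitz in operator norm near $(\lambda_0,t_0)$, uniformly in $a$.

\emph{Step 2: real parameters.} Let $(\lambda,t)=(\lambda_0,t_0)$. For a product $S=\mathcal M_{a_1}\cdots\mathcal M_{a_N}$, put
\[
f_S:=\frac{S1}{\|S1\|_\infty},\qquad\nu_S(f):=\frac{\nu_0(Sf)}{\nu_0(S1)} .
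\]
The weights telescope. So Proposition \ref{length}(2) and Lemma \ref{mult} give
\begin{equation}\label{norms}
\|S1\|\asymp\|S1\|_\infty\asymp\nu_0(S1)\asymp(a_1\cdots a_N)^{t-1}|\bZ(a_1\cdots a_N)|\ge C^{-N},
\end{equation}
with constants independent of $N$. By Lemma \ref{mult}(1), there is $C_0\ge1$ such that for all products $S,S'$ of any length,
\begin{equation}\label{overlap}
\|f_S\|\le C_0,\qquad\nu_0(f_S)\ge C_0^{-1},\qquad\nu_{S'}(f_S)\ge C_0^{-1}.
\end{equation}

\textbf{Claim.} For every $\delta>0$ there is $N$ such that all products $S$ of length $N$ satisfy
\begin{equation}\label{rank-one}
\Big\|\frac{Sf}{\|S1\|_\infty}-\nu_S(f)f_S\Big\|\le\delta\|f\|\qquad(f\in\mathcal H).
\end{equation}

$\lhd$ Let $\mathcal C_K$ be the cone of functions $f\ge0$ with $f(\tau,w)\le e^{K\operatorname{dist}(w,w')}f(\tau,w')$ for all $\tau,w,w'$. On this cone, $\|f\|\lesssim\|f\|_\infty$. A product $S$ of length six appends only nonempty words. By Proposition \ref{length}(2), it maps $\mathcal C_K$ into $\mathcal C_{K'}$, where $K'=Ct_0+\eta K$. Fix $K\ge1$ so large that $K'<K$.

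For $0\ne f\in\mathcal C_K$ we have $f(\tau,w)\asymp f(\tau,\emptyset)$. So Lemma \ref{mult}(3) shows that, after rescaling $f$, we have $Sf\asymp S1$ pointwise. If $f_1,f_2\in\mathcal C_{K'}$ and $f_1\asymp f_2$, then $f_1-cf_2\in\mathcal C_K$ for a uniform $c>0$. Indeed, this follows from
\[
\inf_{0<s\le1}\frac{e^{Ks}-e^{K's}}{e^{Ks}-e^{-K's}}>0 .
\]
Hence $S\mathcal C_K$ has uniformly bounded diameter in the Hilbert metric of $\mathcal C_K$. By Birkhoff's theorem \cite{Bi} (see also \cite{Li}), $S$ contracts this metric by a uniform factor less than $1$.

Now let $S$ have length $N$, a multiple of six. For $f\in\mathcal C_K$ we obtain $c_f\in[0,\|f\|_\infty]$ such that
\[
Sf-c_fS1\in\mathcal C_K,\qquad Sf-c_fS1\le\delta_Nc_fS1,
\]
where $\delta_N\to0$ uniformly. Thus $|\nu_S(f)-c_f|\le\delta_N\|f\|_\infty$, and the left side of \eqref{rank-one} is $\lesssim\delta_N\|f\|$. This extends to all of $\mathcal H$ by linearity, since $f+2\|f\|\in\mathcal C_K$ for real $f$. $\rhd$

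\emph{Step 3: complex parameters.} Take $\delta=(16C_0^3)^{-1}$ and the corresponding $N$. Let $n=mN$, and split the product in \eqref{product} into blocks $S_1(\lambda,t),\dots,S_m(\lambda,t)$ of length $N$. Let $f_i$ and $\nu_i$ be the function and the functional attached in Step 2 to $S_i(\lambda_0,t_0)$. Put
\[
\tilde S_i:=S_i(\lambda,t)/\|S_i(\lambda_0,t_0)1\|_\infty .
\]
By Step 1, \eqref{norms} and \eqref{rank-one}, there is a bidisc $W$, independent of the digits, on which $\|\tilde S_if-\nu_i(f)f_i\|\le2\delta\|f\|$.

Suppose that $0<\|f\|\le4C_0^2|\nu_i(f)|$. The error term is then at most $|\nu_i(f)|/(2C_0)$. By \eqref{overlap},
\[
|\nu_{i-1}(\tilde S_if)|\ge\frac{|\nu_i(f)|}{2C_0},\qquad\|\tilde S_if\|\le2C_0|\nu_i(f)| .
\]
So $\tilde S_if$ satisfies the same hypothesis with $i-1$ in place of $i$. The function $f=1$ satisfies it for $i=m$. By downward induction, $\nu_0(\tilde S_1\cdots\tilde S_m1)\ne0$. Hence $Z_n\ne0$ on $W$. \qed

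\end{document}
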